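\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\gA}{\mathbf{A}}
\newcommand{\gD}{\mathbf{D}}
\newcommand{\gR}{\mathbf{R}}
\newcommand{\gS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Ch}{\mathrm{St}^{E_1}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\BAR}{\mathrm{Bar}}
\newcommand{\lra}{\longrightarrow}

\title{Secondary homological stability for general linear groups of the integers}
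\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the relative homology groups $H_d(\GL_n(\Z),\GL_{n-1}(\Z);\Z)$ are periodic under $(n,d)\mapsto(n+12,d+8)$ in a range of slope $5/6$, and that both the period and the slope are optimal. We also prove that every mod $2$ stability phenomenon of slope at most $1$ for $\GL_n(\Z)$ can be tested on the finite groups $\GL_n(\F_2)$.
\end{abstract}

\maketitle

\section{Introduction}

The failure of homological stability for the general linear groups of the integers is measured by the groups $H_d(\GL_n(\Z),\GL_{n-1}(\Z))$. Maazen and van der Kallen \cite{Maazen,vdK} showed that these vanish in a range of slope $1/2$. Kupers--Miller--Patzt \cite{KMP} raised the slope to $2/3$ with $\Z$-coefficients and to $1$ with $\Z[1/2]$-coefficients, and Bernard--Miller--Sroka \cite{BMS} extended the second result to many other rings. Wang \cite{Wang} proved that the integral slope $2/3$ is optimal. So between the slopes $2/3$ and $1$ there is an infinite amount of unstable homology, all of it $2$-primary torsion.

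One would like to know how this homology is organised. For mapping class groups, Galatius--Kupers--Randal-Williams \cite{GKRW2} discovered \emph{secondary stability}: the relative groups themselves stabilise in a second direction. Our main result determines the secondary stability of $\GL_n(\Z)$.

\begin{atheorem}\label{thm:A}
There are homomorphisms
\[v\colon H_d(\GL_n(\Z),\GL_{n-1}(\Z);\Z)\lra H_{d+8}(\GL_{n+12}(\Z),\GL_{n+11}(\Z);\Z)\]
which are surjective for $6d<5n-33$ and isomorphisms for $6d<5n-39$. The groups $H_{8j}(\GL_{12j}(\Z),\GL_{12j-1}(\Z);\Z)$ are non-zero for all $j\geq1$.
\end{atheorem}

The period and the slope are those of Adams's periodicity theorem for the cohomology of the Steenrod algebra \cite{Adams}. In Section~\ref{sec:optimal} we show that neither can be improved. We have not tried to optimise the constant terms.

The main step of \cite{KMP} is that the coinvariants of the $E_1$-Steinberg module $\Ch(\Z^n)$, $n\geq2$, vanish once $2$ is inverted. Our second result identifies them integrally.

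\begin{atheorem}\label{thm:B}
Let $\Gamma_n(2)$ be the kernel of $\GL_n(\Z)\to\GL_n(\F_2)$. For all $n\geq1$, reduction modulo $2$ induces an isomorphism
\[\Ch(\Z^n)_{\Gamma_n(2)}\overset{\cong}{\lra}\Ch(\F_2^n).\]
\end{atheorem}

It follows that a mod $2$ stability statement of any order, with slope at most $1$, holds over $\Z$ if and only if its reduction holds over $\F_2$; see Corollary~\ref{cor:compare}.

\subsection*{The stability Hopf algebra}
The groups $(\Ch(R^n)\otimes\F_2)_{\GL_n(R)}$ form a commutative Hopf algebra $\Delta_R$. This is the \emph{stability Hopf algebra} of Randal-Williams \cite{RW}, who showed that it governs vanishing lines of slope below $1$. His general theory supplies secondary stabilisation maps over a field, of unspecified period, in a range of slope $3/4$. Wang \cite{Wang} obtained her periodic families by computing with $\Delta_{\F_2}$ in low rank, and our low-rank bounds overlap with her computations.

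By Theorem~\ref{thm:B} we may write $\Delta$ for both $\Delta_\Z$ and $\Delta_{\F_2}$. Let $D$ be its dual, and let $\cA_*=\F_2[\xi_1,\xi_2,\ldots]$ be the dual of the Steenrod algebra $\cA$.

\begin{atheorem}\label{thm:C}\
\begin{enumerate}[(i)]
\item There is a map of Hopf algebras $\pi\colon\Delta\to\cA_*$ which maps a sub-Hopf algebra $\F_2[e,\delta]$ isomorphically onto $\F_2[\xi_1,\xi_2]$. Here $|e|=1$ and $|\delta|=3$, and this subalgebra is all of $\Delta$ in degrees at most $3$.
\item $D$ has exactly one non-zero primitive of degree $4$ and at most one of degree $5$. These primitives are not nilpotent.
\end{enumerate}
\end{atheorem}

Thus $\Delta$ differs from $\cA_*$ already in degree $4$. The extra generator could have produced periodic families of slope $3/4$. The non-nilpotence in (ii) is what rules this out. We prove it by playing off two filtrations of the affine groups, which are exchanged by the transpose.

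\tableofcontents

\section{$E_\infty$-algebras and vanishing lines}

Throughout, $k=\F_2$. Homology has coefficients in $k$ unless we say otherwise, and tensor products over $E_\infty$-algebras and dgas are derived. We use the framework of \cite{GKRW1}.

\subsection{General linear groups as an $E_\infty$-algebra}
For $R=\Z$ or $\F_2$, direct sum makes
\[\gR=\gR_R=\bigoplus_{n\geq0}C_*(B\GL_n(R);k)\]
an augmented $E_\infty$-algebra, graded by the \emph{rank} $n$. We write $H_{n,d}$ for homology in rank $n$ and degree $d$, and $\Sigma^{a,b}$ for the shift of bidegrees. If $\sigma\in H_{1,0}(\gR)$ is the generator, then $H_{n,d}(\gR/\sigma)=H_d(\GL_n(R),\GL_{n-1}(R))$. All modules are assumed to be of finite type, bounded below in rank, and bounded below in degree in each rank.

Let $S(M)$ be the poset of splittings $M=A\oplus B$ into non-zero summands. By Charney \cite{Charney}, $S(R^n)$ is $(n-2)$-spherical, and $\Ch(R^n)$ denotes its top reduced homology. The rank $n$ part of $\BAR(\gR)=k\otimes_\gR k$ is given by the reduced chains of $(\Sigma^2S(R^n))_{h\GL_n(R)}$. Its homology therefore vanishes for $d<n$, and
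\[(\Delta_R)_n\coloneqq H_{n,n}(\BAR(\gR))=(\Ch(R^n)\otimes k)_{\GL_n(R)}\]
defines a sub-Hopf algebra of $H_{*,*}(\BAR(\gR))$. Let $D_R$ be its dual, and let $e\in(\Delta_R)_1$ be the suspension of $\sigma$.

\subsection{Vanishing lines}
The idea of this subsection is due to Randal-Williams \cite{RW}. For an $\gR$-module $N$, put $N^!=\mathbb R\Hom_\gR(N,k)$. This is a module over $\gD=\mathbb R\Hom_\gR(k,k)$, and by bar--cobar duality $k\otimes_\gD N^!$ is the linear dual of $N$. The cohomology of $\gD$ vanishes for $d<n$, so truncation gives a map of dgas $D_R\to\gD$.

For a sub-Hopf algebra $B\subseteq D_R$ and a complex of $B$-modules $M$, put
\[H^B_{n,d}(M)=\Ext_B^{n-d,n}(M,k).\]
There is a natural map $H_{n,d}(N)\to H^B_{n,d}(N^!)$. A primitive $z\in B^\vee$ of degree $a$ defines a class $[z]\in H^B_{a,a-1}(k)$.

\begin{lemma}\label{lem:descent}
Call $(a,b)$ \emph{allowed} if $b>a>0$, or if $b=a$ and $k\otimes_BD_R$ is non-zero in degree $a$.
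\begin{enumerate}[(i)]
\item If $H^B_{n,d}(N^!)\neq0$, then $H_{n-a,d-b}(N)\neq0$ for some allowed $(a,b)$.
\item If $H_{n,d}(N)\neq0$ but $H^B_{n,d}(N^!)=0$, then $H_{n-a,d-b+1}(N)\neq0$ for some allowed $(a,b)$ with $a>0$.
\end{enumerate}
In particular, for $\lambda\leq1$, $H_{n,d}(N)$ vanishes for all $d<\lambda n-c$ if and only if $H^{D_R}_{n,d}(N^!)$ does.
\end{lemma}

\begin{proof}
The cohomology of $\gD$ is a connected Hopf algebra, so it is free over $B$ by the Milnor--Moore theorem. Hence the cohomology $V$ of $k\otimes_B\gD$ lies in allowed bidegrees. Filter $k\otimes_BN^!=(k\otimes_B\gD)\otimes_\gD N^!$ by the rank of the first factor and dualise. This gives a spectral sequence $V^\vee\otimes H_{*,*}(N)\Rightarrow H^B_{*,*}(N^!)$, with finitely many columns in each rank, in which the column $1\otimes H_{*,*}(N)$ consists of permanent cycles. Both (i) and (ii) follow. The last claim follows from them by induction on $n$.
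\end{proof}

\section{Proof of Theorem \ref{thm:B}}

Let $R$ be $\Z$ or $\F_2$. Let $W$ be a summand of corank $m$ in a finitely generated free $R$-module $E$, and let $\GL(E,W)$ be the group of automorphisms of $E$ fixing $W$ pointwise. Over $\Z$, a bar denotes reduction modulo $2$, and $\Gamma(E,W)$ is the kernel of the surjection $\GL(E,W)\to\GL(\bar E,\bar W)$.

\subsection{Relative Steinberg modules}
Let $\cT^+(E,W)$ be the poset of submodules $V$ such that $V\cap W=0$ and $V+W$ is a summand. For $W\neq0$, the subposet of non-zero $V$ is $(m-1)$-spherical \cite{KMP,GKRW3}. Filtering by rank identifies its top reduced homology as
\[\St(E,W)=\ker\Big(\partial\colon\bigoplus_{\mathrm{rk}\,V=m}\St(V)\lra\bigoplus_{\mathrm{rk}\,V=m-1}\St(V)\Big),\]
where $\St(V)$ is the Steinberg module. We put $\St(E,0)=\St(E)$ and $\St(W,W)=\Z$. A basis $v_1,\ldots,v_m$ of a complement of $W$ gives an apartment $[v_1,\ldots,v_m]$ in the source of $\partial$.

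For $R=\Z$ we use the generators of $\St(E,W)$ found in \cite[Sections 3.2 and 4.2]{KMP}, or in \cite{AR} if $W=0$. We need only this property: each generator is a sum of such apartments involving only the lines spanned by $v_j$ and $v_j\pm a_j$, for one sign and one $a_j$ for each $j$. Here $v_1,\ldots,v_m$ is a basis of a complement, and $a_j$ either lies in $W$ or equals $v_i$ with $i<j$.

The next lemma is an analogue of the computation of Lee--Szczarba \cite{LS} at level $3$.

\begin{lemma}\label{lem:level2}
The map $\St(E,W)_{\Gamma(E,W)}\to\St(\bar E,\bar W)$ is an isomorphism.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Choose a surjection $f\colon E\to\Z$ with kernel $H\supseteq W$. Let $Y\subseteq\St(E,W)$ consist of the elements that are sums of apartments on whose vectors $f$ takes values in $\{0,\pm1\}$.

First, $Y$ surjects onto the coinvariants. Given a generator as above, choose $f'\equiv f\pmod2$ with $f'(W)=0$ and $f'(v_j)\in\{0,\pm1\}$. By choosing the signs in order, we can also arrange that $f'(v_j\pm a_j)\in\{0,\pm1\}$. The primitive covectors $f$ and $f'$ lie in one $\Gamma(E,W)$-orbit, so a translate of the generator lies in $Y$.

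Next we compute $Y$. Using the relation $[v,v']=[v,v'-v]+[v'-v,v']$, write $z\in Y$ as $\sum_{f(v)=1}z_v\cdot[v]$, where $z_v$ is a sum of apartments for $(H,W)$. Looking at flags that begin with the line of $v$ shows that the $z_v$ are unique. For $W\neq0$, the same observation shows that $\partial z=0$ if and only if every $\partial z_v$ vanishes and $\sum z_v=0$. Thus
\[Y\cong\St(H,W)\otimes J,\]
where $J=\Z[f^{-1}(1)]$ if $W=0$, and $J$ is the kernel of the augmentation of $\Z[f^{-1}(1)]$ otherwise. Over $\F_2$ this argument gives $\St(\bar E,\bar W)\cong\St(\bar H,\bar W)\otimes\bar J$.

The subgroup $G\subseteq\Gamma(E,W)$ fixing $H$ pointwise acts on the lines spanned by $f^{-1}(1)\cong H$ through the maps $h\mapsto\pm h+2h'$. It is generated by point reflections, and if $g$ fixes $p$ then $(g-1)h=(g-1)(h-p)$. So $J_G=\bar J$. By induction, the coinvariants of $Y$ under the stabiliser of $H$ in $\Gamma(E,W)$ map isomorphically to $\St(\bar E,\bar W)$. This isomorphism factors through a surjection onto $\St(E,W)_{\Gamma(E,W)}$, which proves the lemma.
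\end{proof}

\subsection{Split Steinberg modules}
For $W\neq0$, let $\Ch(E,W)$ be the top reduced homology of the $(m-1)$-spherical poset of splittings $(A,B)$ with $W\subseteq B$; it is $\Z$ if $m=0$. The maps $(A,B)\mapsto B$ and $(A,B)\mapsto A$ give natural filtrations \cite[Section 4.3]{KMP}, \cite{GKRW3} with
\begin{align*}
\mathrm{gr}\,\Ch(E)&=\bigoplus_{U\neq0}\St(U)\otimes\Ch(E,U),\\
\mathrm{gr}\,\Ch(E,W)&=\bigoplus_{V\in\cT^+(E,W),\ \mathrm{rk}\,V<m}\St(E/V,W)\otimes\Ch((E/W)^\vee,V^\circ)\qquad(m\geq1).
\end{align*}
Here $U$ runs over summands, and $V^\circ$ is the annihilator of $V$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first show by induction on $m$ that $\Ch(E,W)_{\Gamma(E,W)}\cong\Ch(\bar E,\bar W)$. The $\Gamma(E,W)$-orbits in $\cT^+(E,W)$ correspond to the elements of $\cT^+(\bar E,\bar W)$. The stabiliser of $V$ is an extension of $\Gamma(E/V,W)$ by $\Gamma((E/W)^\vee,V^\circ)$, and the latter group acts trivially on $\St(E/V,W)$. By the inductive hypothesis and Lemma~\ref{lem:level2}, the composite
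\[(\mathrm{gr}\,\Ch(E,W))_{\Gamma(E,W)}\twoheadrightarrow\mathrm{gr}\big(\Ch(E,W)_{\Gamma(E,W)}\big)\lra\mathrm{gr}\,\Ch(\bar E,\bar W)\]
is an isomorphism. Hence the second map is one too, which completes the induction. The same argument applied to the first filtration proves the theorem.
\end{proof}

So $\Delta_\Z\to\Delta_{\F_2}$ is an isomorphism of Hopf algebras. The complex $N^!$ is unchanged by base change along $\gR_\Z\to\gR_{\F_2}$, so Lemma~\ref{lem:descent} gives the following.

\begin{corollary}\label{cor:compare}
Let $N$ be an $\gR_\Z$-module and $\lambda\leq1$. The homology of $N$ vanishes for $d<\lambda n-c$ if and only if that of $N\otimes_{\gR_\Z}\gR_{\F_2}$ does.
\end{corollary}

\section{Proof of Theorem \ref{thm:C}}

In this section $\gR=\gR_{\F_2}$, and Steinberg modules have coefficients in $k$. If the homology of $N\otimes_\gR k$ vanishes for $d<n$, we call $\bigoplus_nH_{n,n}(N\otimes_\gR k)$ the \emph{bottom homology} of $N$. It is a right exact functor of $N$. It is a right $\Delta$-comodule, and so a left $D$-module, with $D$ lowering the rank.

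\subsection{Affine groups}
For a finite-dimensional vector space $W$, let $\gA(W)$ be the chains on the groupoid of injections $W\to E$, with rank $\dim E/W$. Pushout over $W$ makes it an $E_\infty$-algebra over $\gR=\gA(0)$. It is functorial for linear maps of $W$, and there are external products $\gA(W)\otimes\gA(W')\to\gA(W\oplus W')$. For $W'\subseteq W$ there is also a \emph{forgetful map} of modules $\gA(W)\to\gA(W')$, which raises the rank by $\dim W/W'$.

Dually, let $\gA'(Q)$ be the chains on the groupoid of surjections $M\to Q$, with rank the dimension of the kernel. Linear duality gives an involution of $\gR$, and hence of $\Delta$, which exchanges $\gA(Q^\vee)$ and $\gA'(Q)$. So each statement below has a dual, whose notation we mark by a prime.

\begin{lemma}\label{lem:filtrations}\
\begin{enumerate}[(i)]
\item The $\gR$-module $k$ has an increasing filtration with quotients
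\[\Sigma^{a,a}\big(\St(k^a)\otimes\gA(k^a)\big)_{h\GL_a(k)},\qquad a\geq0.\]
Stage $1$ is the cofibre $F$ of the forgetful map $\Sigma^{1,0}\gA(k)\to\gR$.
\item For $W\neq0$, the $\gR$-module $\gA(W)$ has an increasing filtration with quotients
\[\Sigma^{b,b}\big(\St(E,W)\otimes\gA'(E/W)\big)_{h\GL(E,W)},\qquad E=W\oplus k^b,\quad b\geq0.\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The poset of non-zero subspaces $U\subseteq M$ is contractible for $M\neq0$. So $k$ is the cofibre of the map to $\gR$ from the chains on the category of pairs $(M,U)$. Here $M'$ acts by $(M,U)\mapsto(M\oplus M',U)$. Now filter by $\dim U$.

(ii) The poset $\cT^+(\tilde E,W)$ has a least element. So $\gA(W)$ is equivalent to the chains on the category of pairs $(W\to\tilde E,V)$ with $V\in\cT^+(\tilde E,W)$. Here $M'$ acts by $(\tilde E,V)\mapsto(\tilde E\oplus M',V\oplus M')$. Filter by $b=\dim\tilde E/(V+W)$. With $E=\tilde E/V$, the link of $V$ in the previous stage has reduced homology $\St(E,W)$ in degree $b-1$. Finally, a surjection $\tilde E\to E$ under $W$ is the same as a surjection $\tilde E/W\to E/W$.
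\end{proof}

By (ii) and induction on rank, the bottom homology $X(W)=\bigoplus_mX_m(W)$ of $\gA(W)$ is defined. It is a commutative comodule algebra, so primitives of $D$ act on it by derivations. We have $X_0(W)=k$ and $X_1(W)=H_1(BW)=W$. The map to $X(0)=k$ shows that the elements of positive rank form a submodule.

Write $X=X(k)$, and let $x_1$ generate $X_1$. The bottom homology of $F$ in rank $n>0$ is $X_{n-1}$. So $F\to k$ induces maps
\[c\colon X_{n-1}\lra\Delta_n,\]
and $(gh)(c(\alpha))=g(c(h\cdot\alpha))$ for all $g,h\in D$ with $g$ of positive degree.

\begin{lemma}\label{lem:products}
The external product $X^{\otimes a}\to X(k^a)$ is surjective.
\end{lemma}

\begin{proof}
The rank $m$ part of $\gA(W)$ is given by $(B\Hom(M,W))_{h\GL(M)}$, where $M=k^m$. The functor $B\Hom(-,W)$ takes sums to products. Therefore the rank $m$ part of $\BAR(\gA(W))$ is given by $(\Sigma^2S(M)\wedge B\Hom(M,W)_+)_{h\GL(M)}$. So the cofibre of $\BAR(\gR)\to\BAR(\gA(W))$ begins in degree $m+1$, with the group
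\[(\Ch(M)\otimes M^\vee)_{\GL(M)}\otimes W.\]
Since $\BAR(\gA(W)\otimes_\gR k)\simeq\BAR(\gA(W))\otimes_{\BAR(\gR)}k$, this group surjects naturally onto the indecomposables of $X(W)$ in rank $m$. It is additive in $W$, so $X(k^a)$ is generated by the images of the $a$ coordinate maps $X\to X(k^a)$.
\end{proof}

\subsection{Comparison with the Steenrod algebra}
Let $\gS=\bigoplus_n\Sigma^\infty_+B\GL_n(k)$. Taking the underlying set of a vector space turns sums into products. By the multiplicative Barratt--Priddy--Quillen theorem (see \cite{GGN}), this gives a map of ungraded $E_\infty$-rings $\gS\to\bS$. The composite $\gS\to\bS\to k$ is the augmentation, since non-zero vector spaces have even cardinality. We obtain a map of Hopf algebras
\[\pi_*(k\otimes_\gS k)\lra\pi_*(k\otimes_\bS k)=\cA_*.\]
Additively the source is $\cA_*\otimes H_{*,*}(\BAR(\gR))$, so its part with $d=n$ is a sub-Hopf algebra isomorphic to $\Delta$. Let $\pi\colon\Delta\to\cA_*$ be the restriction. As $\gS/\sigma$ base changes to $\bS/2$, we have $\pi(e)=\xi_1$.

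In the same way, an injection $W\to E$ makes $E$ a finite free $W$-set, and the $K$-theory of such sets is $\Sigma^\infty_+BW$. This gives maps
\[\kappa\colon X_m(W)\lra H_m(BW)\]
which are natural in $W$, multiplicative, and compatible with the coactions along $\pi$. Forgetful maps correspond to restriction of actions, that is, to transfers.

Recall that the cofibre of the transfer from $BW$ to $B(\ker y)$, for $0\neq y\in W^\vee$, is the suspended Thom spectrum $\Sigma BW^{-y}$. Its cohomology is $y^{-1}\Sym(W^\vee)$, shifted by one. In particular $F$ maps to $\Sigma\mathbb RP^\infty_{-1}$. In $H^*(\mathbb RP^\infty_{-1})$ we have $Q_1y^{-1}=y^2$ and $\mathrm{Sq}^4y^{-1}=y^3$. Therefore
\begin{equation}\label{eq:detect}
\kappa(\alpha)\neq0\quad\Longrightarrow\quad
\begin{cases}\pi c(\alpha)\equiv\xi_2\pmod{\xi_1^3}&\text{if }\alpha\in X_2,\\ \pi c(\alpha)\neq0&\text{if }\alpha\in X_3.\end{cases}
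\end{equation}

\begin{lemma}\label{lem:kappa}
The map $\kappa\colon X_m(W)\to H_m(BW)$ is an isomorphism for $m\leq2$ and is surjective for $m=3$.
\end{lemma}

\begin{proof}
In rank $1$, the set $E$ has two $W$-orbits, and $\GL(E,W)=W$ fixes one and translates the other. This settles $m=1$.

Now let $W=k$ and let $N$ be the cofibre of $\gR\to\gA(k)$. Its homology is $\tilde H_*(\Z/2)$ in rank $1$ and $H_*(S_4,S_3)$ in rank $2$. The map $\sigma$ is induced by the inclusion of a double transposition. As $H_1(S_4,S_3)=0$, there is an exact sequence
\[H_2(\Z/2)\lra H_2(S_4,S_3)\lra X_2\lra H_1(\Z/2)\lra0.\]
The second group is $k$. The first map is non-zero, because $w_2$ of the permutation representation vanishes on $S_3$ but not on a double transposition. So $X_2$ is spanned by one class $x_2$, coming from the top cell of a map $\Sigma^{1,1}\gR/\sigma\to N$ that extends $x_1$. Its coaction contains $x_1\otimes e$, so $\kappa(x_2)\neq0$.

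The ring $H_*(B\Z/2)$ is a divided power algebra. Hence $x_1^2=0$ and $\kappa(x_1x_2)\neq0$. The case of general $W$ now follows from Lemma~\ref{lem:products}.
\end{proof}

\subsection{Functionals on $X$}
Let $W=\langle w\rangle$ be a line and $0\neq\lambda\in X_m^\vee$, with $m\geq1$. The \emph{layer} of $\lambda$ is the least $b$ such that $\lambda$ is non-zero on the bottom homology of stage $b$ in Lemma~\ref{lem:filtrations}(ii). We have $1\leq b\leq m$. Put $E=W\oplus k^b$ and $Q=E/W$. Then $\lambda$ induces a non-zero $\GL(E,W)$-invariant functional on $\St(E,W)\otimes X'_{m-b}(Q)$.

A basis $u_0,\ldots,u_b$ of $E$ with $\sum u_j=w$ defines a class in $\St(E,W)$, carried by the spans of its non-empty proper subsets. We call this class a \emph{simplex}, and write $y_j\in Q$ for the image of $u_j$. The non-zero elements of $\cT^+(E,W)$ correspond to the non-empty proper affine subspaces of $\{f\in E^\vee:f(w)=1\}$. Under this correspondence simplices are the classes of affine bases, so they generate $\St(E,W)$ \cite{Bjorner}. They form one orbit, with stabiliser $S_{b+1}$. So the induced functional is determined by its value on a simplex, which is an $S_{b+1}$-invariant element of $X'_{m-b}(Q)^\vee$.

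\begin{proposition}\label{prop:layers}
For $m=3,4$, every non-zero $\lambda\in X_m^\vee$ has layer $1$ or $m$. The functionals that vanish on stage $1$ form a space of dimension at most $1$, and $\dim X_3\leq2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:kappa}, $X'_q(Q)^\vee=\Sym^qQ$ for $q\leq2$. For $b=2,3$ there are no non-zero $S_{b+1}$-invariants in $Q$. This excludes $b=m-1$, and leaves only the case $m=4$, $b=2$. Once that is excluded, the remaining claims follow because $X'_0(Q)$ and $X'_2$ are one-dimensional.

So suppose that $\lambda\in X_4^\vee$ has layer $2$. Its value on a simplex must be the unique non-zero quadratic invariant $s_2(y_0,y_1,y_2)$, where $s_2$ is the second elementary symmetric function.

Now take $E=W\oplus k^3$ and $Q=E/W$. Let $N$ be the homotopy colimit of the modules $\gA'(E/(V+W))$ over $V\in\cT^+(E,W)$, with ranks shifted as in Lemma~\ref{lem:filtrations}, modulo the part with $\dim V\geq2$. It maps to the quotient of $\gA(W)$ by stage $1$. So $\lambda$ gives a $\GL(E,W)$-invariant functional on the bottom homology $H$ of $N$ in rank $4$. There is an exact sequence
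\[\bigoplus_\ell\St(E/\ell,W)\otimes X'_2(Q/y_\ell)\lra H\lra\St(E,W)\otimes X'_1(Q)\lra0.\]
Here $\ell\neq W$ runs over the lines of $E$, and $y_\ell\in Q$ spans the image of $\ell$.

Let $F_y$ be the rank $2$ bottom homology of the cofibre of $\Sigma^{1,0}\gA'(Q)\to\gA'(Q/y)$. By Lemma~\ref{lem:kappa} and the description of the cofibre of the transfer, $F_y$ is dual to $y^{-1}\Sym^2Q$. In particular it is an extension of $X'_1(Q)$ by $X'_2(Q/y)$. Projection to the flags through $\ell$ defines maps
\[\partial_\ell\colon\St(E,W)\to\St(E/\ell,W)\qquad\text{and}\qquad H\to\St(E/\ell,W)\otimes F_{y_\ell}.\]
These exhibit $H$ as the pullback of the extension $\bigoplus_\ell\St(E/\ell,W)\otimes F_{y_\ell}$ along $(\partial_\ell\otimes1)_\ell$.

Let $\cL=\sum_{y\neq0}y^{-1}\Sym^2Q$, a space of rational functions containing $Q$. For $z\in\St(E,W)$ and $\phi\in\cL^\vee$, the tuple $(z\otimes\phi,(\partial_\ell z\otimes\phi)_\ell)$ lies in this pullback. So $\lambda$ determines an equivariant linear map $\Lambda\colon\St(E,W)\to\cL$. Taking $\phi$ to vanish on $Q$ shows that on a simplex
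\[\Lambda=s_2(y_0,y_1,y_2,y_3)\sum_j\frac1{y_j}\]
modulo $Q$. The difference of the two sides is an $S_4$-invariant element of $Q$, so the formula holds exactly.

An affine plane and a point outside it contain four affine bases, and the corresponding simplices sum to zero. For a suitable basis $p,q,r$ of $Q$, and $t=p+q+r$, their tuples $(y_j)$ are
\[(p,q,r,t),\quad(p,p+q,p+r,t),\quad(q,q+p,q+r,t),\quad(r,r+p,r+q,t).\]
The corresponding values of $s_2+t^2$ are
\[pq+qr+rp,\qquad p^2+qr,\qquad q^2+rp,\qquad r^2+pq.\]
For each of the seven non-zero $y\in Q$, the values of $s_2$ on the tuples containing $y$ add up to $yt$. So the four values of $\Lambda$ add up to $7t\neq0$, a contradiction.
\end{proof}

\subsection{Two relations between $X$ and $X'$}

\begin{lemma}\label{lem:reroot}
Let $g\in D_n$, with $n\geq2$. Then $g\circ c$ is non-zero on stage $1$ if and only if $g(c'(x_1'\beta))\neq0$ for some $\beta\in X'_{n-2}$.
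\end{lemma}

\begin{proof}
Consider the groupoid of pairs $(W\to\tilde E,V)$ with $b=1$. It is the product of $B\Z/2$, which records $\tilde E/V$, and the groupoid of surjections $\tilde E/W\to k$. Its chains form the module $N=C_*(B\Z/2)\otimes\gA'(k)$. The quotient of stage $1$ by stage $0$ is $\tilde C_*(B\Z/2)\otimes\gA'(k)$. So the image of stage $1$ in $X_{n-1}$ is spanned by the images of the classes $\iota\otimes\beta\in H_{*,*}(N\otimes_\gR k)$, where $\iota$ generates $H_1(B\Z/2)$.

Remembering instead the surjection $\tilde E\to\tilde E/(V+W)$ gives a map $N\to\gA'(k)$. Since $\tilde E=\tilde E/V\times_k\tilde E/W$, this map is multiplication by the rank $1$ part of $\gA'(k)$, and it sends $\iota\otimes\beta$ to $x_1'\beta$. The maps $c$ and $c'$ are induced by the forgetful maps to the augmentation ideal of $\gR$, and the two composites from $N$ agree. Hence $c$ takes the image of $\iota\otimes\beta$ to $c'(x_1'\beta)$.
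\end{proof}

\begin{lemma}\label{lem:triangle}
Let $g\in D_n$, and suppose that $g(c'(\alpha\beta))\neq0$ for some $\alpha,\beta\in X'$ of positive rank. Then $g\cdot\eta=x_1$ for some $\eta\in X_{n+1}$.
\end{lemma}

\begin{proof}
Take a simplex $u_0,u_1,u_2$ in $E=W\oplus k^2$. Then $y_0,y_1,y_2$ are the non-zero vectors of $Q$. Form the homotopy colimit of $\gA'(E/(V+W))$ over the spans $V$ of the proper subsets of $\{u_0,u_1,u_2\}$, modulo the part with $\dim V=2$. This is a module
\[N=\Sigma^{1,1}\,\mathrm{cofibre}\Big(\Sigma^{1,0}\gA'(Q)\lra\bigoplus_{j=0}^2\gA'(Q/y_j)\Big)\]
with a map to the cofibre of $\gR\to\gA(W)$. Its bottom homology is $k^3$ in rank $1$, and each of the three generators maps to $x_1$.

Let $i_j\colon\gA'(Q)\to\gA'(\langle y_j\rangle)$ take the preimage of $\langle y_j\rangle$. Projecting to the $j$th summand and taking kernels of the surjections onto $Q/y_j$ gives a map $N\to\Sigma^{1,1}F'$. It is the $j$th coordinate in rank $1$, and it induces $i_j$ on $\gA'(Q)$.

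Let $z$ be a class in the bottom homology of $N$ lifting the external product $\alpha\times\beta\in X'(Q)$, and let $\eta\in X_{n+1}$ be its image. All the maps above are $D$-linear, so
\[g\cdot\eta=\sum_{j=0}^2g\big(c'(i_j(\alpha\times\beta))\big)\,x_1.\]
The class $\alpha\times\beta$ restricts to zero on the two axes and to $\alpha\beta$ on the diagonal. So $g\cdot\eta=x_1$.
\end{proof}

Steenrod operations of degree $4$ or $5$ vanish on $H^1(B\Z/2)$. By means of $\kappa$, it follows that their images in $D$ cannot produce $x_1$. Lemma~\ref{lem:triangle} therefore gives
\begin{equation}\label{eq:steenrod}
\pi c'(x_1'\beta)=0\qquad\text{for }\beta\in X'_2\text{ or }X'_3.
\end{equation}

\subsection{Primitives of degree four and five}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Lemma~\ref{lem:filtrations}(i),
\[\dim\big(\Delta_n/c(X_{n-1})\big)\leq\sum_{a\geq2}\dim\big(\St(k^a)\otimes X_{n-a}(k^a)\big)_{\GL_a(k)}.\]
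The module $\St(k^a)$ is absolutely simple, projective and self-dual. So each term is its multiplicity as a composition factor of $X_{n-a}(k^a)$. For $n\leq5$, the terms with $a\geq3$ vanish because $\dim X_{n-a}(k^a)\leq6<\dim\St(k^a)$.

The multiplicity of $\St(k^2)$ in $H_q(Bk^2)$ is $0,1,1,1$ for $q=0,1,2,3$. By Lemma~\ref{lem:products} and Proposition~\ref{prop:layers} we have $\dim X_3(k^2)\leq6$, so the kernel of $\kappa$ on $X_3(k^2)$ has dimension at most $2$. We conclude that
\begin{equation}\label{eq:count}
\dim\big(\Delta_n/c(X_{n-1})\big)\leq0,\,0,\,1,\,1,\,2\qquad\text{for }n=1,2,3,4,5.
\end{equation}

In particular $\Delta_1,\Delta_2,\Delta_3$ have dimensions at most $1,1,2$. Put $\delta=c(x_2)$. By \eqref{eq:detect}, $\pi$ maps $k[e,\delta]$ isomorphically onto $k[\xi_1,\xi_2]$. So $k[e,\delta]$ agrees with $\Delta$ in degrees at most $3$, and is therefore a sub-Hopf algebra. This proves (i).

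By \eqref{eq:detect}, $c(x_1x_2)\neq0$. By duality, $\rho\coloneqq c'(x_1'x_2')$ is non-zero too, while $\pi(\rho)=0$ by \eqref{eq:steenrod}. Since $\pi$ is injective on the decomposables of degree $4$, the class $\rho$ is indecomposable. So there is a primitive $\tau\in D_4$ with $\tau(\rho)=1$.

For $n=4,5$, let
\[L_n=\{g\in D_n: g(c'(x_1'\beta))=0\text{ for all }\beta\in X'_{n-2}\}.\]
We claim that $L_n$ contains no non-zero primitive. By Lemma~\ref{lem:reroot}, Proposition~\ref{prop:layers} and \eqref{eq:count}, we have $\dim L_4\leq2$ and $\dim L_5\leq3$. By \eqref{eq:steenrod}, $L_n$ contains the image of the degree $n$ part of $\cA$. This image is two-dimensional and restricts isomorphically to the dual of $k[e,\delta]_n$.

Let $\epsilon\in D_1$ be dual to $e$. The element $\epsilon\tau$ lies in $L_5$, because $\tau\cdot X'_4=0$. It vanishes on $k[e,\delta]$ and takes the value $1$ on $e\rho$. We have thus found bases of $L_4$ and $L_5$ which remain independent on decomposables. Primitives vanish on decomposables, so the claim follows.

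So the map $P\mapsto P(c'(x_1'\,\cdot\,))$ embeds the primitives of degree $n$ in $(X'_{n-2})^\vee$. For $n=4$ this space is one-dimensional. For $n=5$ the image annihilates the non-zero class $x_1'x_2'$, and $\dim X'_3\leq2$. So there is at most one non-zero primitive in each degree.

Let $P$ be one of them. By the claim and its dual, there are $\beta\in X_{n-2}$ and $\beta'\in X'_{n-2}$ with
\[P(c(x_1\beta))=P(c'(x_1'\beta'))=1.\]
We show by induction on $j\geq0$ that $x_1\in P^j\cdot X$ and $x_1'\in P^j\cdot X'$. Suppose that $x_1'=P^j\cdot\eta'$. The element $P$ acts as a derivation, and $P\cdot\beta'=0$ for reasons of rank. Hence
\[P^{j+1}(c'(\eta'\beta'))=P\big(c'(P^j\cdot(\eta'\beta'))\big)=P(c'(x_1'\beta'))=1.\]
By Lemma~\ref{lem:triangle}, $x_1\in P^{j+1}\cdot X$. The dual argument gives $x_1'\in P^{j+1}\cdot X'$. So no power of $P$ is zero.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

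Now let $\gR=\gR_\Z$, and let $\tilde\gR$ be the same algebra with integral chains. Put $M=(\gR/\sigma)^!$. This is the two-dimensional $D$-module on which $D_1$ acts non-trivially. Restricted along $\pi^\vee\colon\cA\to D$, it is the cohomology of the Moore spectrum.

By Theorem~\ref{thm:C}(i), $\pi^\vee$ is injective on each of the following sub-Hopf algebras of $\cA$: the subalgebra $\cA(1)$, the exterior algebra $\Lambda(Q_1)$, and the dual $\mathcal E$ of $k[\xi_2]/(\xi_2^4)$. Moreover $\cA(1)=D$ in degrees at most $3$. Write $h_i=[e^{2^i}]$.

We use the following classical facts (see \cite{Adams} and \cite[Chapter 3]{Ravenel}), stated in the grading $(n,d)=(t,t-s)$.
\begin{enumerate}[(a)]
\item $H^{\cA(1)}(M)$ is concentrated in the bidegrees $(0,0)$, $(2,1)$, $(3,2)$, $(4,2)$, $(5,3)$, $(7,4)$ and their translates by non-negative multiples of $(12,8)$.
\item $H^\cA_{12,8}(k)=0$. The group $H^\cA_{12,8}(M)$ is generated by Adams's periodicity class, which maps to $h_0^3h_3$ on the top cell and restricts non-trivially to $\Lambda(Q_1)$.
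\end{enumerate}

\subsection{The periodicity map}

\begin{lemma}\label{lem:edge}
The groups $H_{n,d}(\gR/\sigma)$ and $H_{n,d}(\tilde\gR/\sigma)$ vanish for $3d<2n-2$ and for $(n,d)=(13,8)$.
\end{lemma}

\begin{proof}
By (a), $H^{\cA(1)}(M)$ vanishes in these bidegrees. For $B=\cA(1)$, every allowed $(a,b)$ with $a>0$ satisfies $3(b-1)>2a$. The first claim follows from Lemma~\ref{lem:descent}(ii) by induction on $n$. The integral groups are finitely generated, and for $d<n$ they vanish after inverting $2$ by \cite[Theorem A]{KMP}. This gives the second claim.
\end{proof}

Let $\theta$ generate $H_1(\GL_1(\Z))$. The determinant detects $H_1(\GL_3(\Z))$, so $\sigma$ annihilates $Q^1\sigma+\sigma\theta$; here $Q^s$ is a Dyer--Lashof operation. Put
\[z=Q^4Q^2(Q^1\sigma+\sigma\theta)\in H_{8,7}(\gR).\]
The localisation $\gR\to\gR[\sigma^{-1}]$ is an $E_\infty$-map, so a power of $\sigma$ annihilates $z$. By Lemma~\ref{lem:edge}, $H_{n,8}(\gR/\sigma)=0$ for $n\geq13$, and hence $\sigma^4z=0$. The homology suspension kills products and commutes with the $Q^s$, so it sends $z$ to $e^8$. That is, $z$ maps to $h_3\in H^D(k)$.

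Choose a class in $H_{12,8}(\gR/\sigma)$ with boundary $\sigma^3z$. It lifts to $\tilde\gR/\sigma$ because $H_{12,7}(\tilde\gR/\sigma)=0$. Since $H_{13,8}(\tilde\gR/\sigma)=0$, the lift extends to a map of $\tilde\gR$-modules
\[v\colon\Sigma^{12,8}\tilde\gR/\sigma\lra\tilde\gR/\sigma.\]
This is the map in Theorem~\ref{thm:A}. Let $\gR/(\sigma,v)$ be the cofibre of its reduction modulo $2$, and put $C=(\gR/(\sigma,v))^!$.

Let $B_1=(\Delta/(e))^\vee$. As a $B_1$-module, $M$ is the sum of two copies of $k$, in bidegrees $(0,0)$ and $(1,1)$.

\begin{lemma}\label{lem:matrix}
Over $B_1$, the map $v^!$ is a triangular matrix with both diagonal entries equal to $[\delta]^4$.
\end{lemma}

\begin{proof}
The entries lie in $H^{B_1}(k)$, in the bidegrees $(12,8)$, $(11,7)$ and $(13,9)$. The lowest element of positive degree in $\Delta/(e)$ is $\delta$. So the cobar complex is spanned by $[\delta]^4$ in bidegree $(12,8)$, and is zero in bidegree $(11,7)$. By (b), the diagonal entry on the bottom cell is non-zero. The trace of $v^!$ lies in $H^D_{12,8}(k)$, and its restriction to $\Lambda(Q_1)$ factors through $H^\cA_{12,8}(k)=0$. As $[\delta]^4$ restricts non-trivially to $\Lambda(Q_1)$, the two diagonal entries agree.
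\end{proof}

\subsection{A vanishing line of slope $5/6$}
Define the \emph{weight} of the bidegree $(n,d)$ to be $6d-5n$. A primitive of degree $a$ then gives a class of weight $a-6$. For a complex of $B$-modules $K$ and $x\in H^B(k)$, let $K/x$ be the tensor product of $K$ with the fibre of $x$. There is a long exact sequence
\[\cdots\lra H^B(K)\overset{x}{\lra}H^B(K)\lra H^B(K/x)\lra\cdots.\]

\begin{lemma}\label{lem:steps}
Let $B\subseteq D$ be a sub-Hopf algebra and $K$ a finite complex of $B$-modules.
\begin{enumerate}[(i)]
\item Suppose that $x$ has weight $-\mu\leq0$ and that $x^l$ annihilates $H^B(K)$. If $H^B(K/x)$ lies in weights $\geq\nu$, then $H^B(K)$ lies in weights $\geq\nu-(l-1)\mu$.
\item Let $\zeta\in B^\vee$ be a primitive of degree $a\leq5$, and put $B'=(B^\vee/(\zeta))^\vee$. Let $j$ be the largest integer with $2^ja\leq5$, and suppose that $\zeta^{2^j}\neq0$. If $H^{B'}(K)$ lies in weights $\geq\nu$, then so does $H^B(K')$, where $K'=K/([\zeta],[\zeta^2],\ldots,[\zeta^{2^j}])$.
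\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because the cokernel of $x$ embeds in $H^B(K/x)$.

For (ii), the module $B\otimes_{B'}k$ is dual to the subalgebra generated by $\zeta$. As a comodule, this subalgebra is the tensor product of the spans of $\{1,\zeta^{2^i}\}$ for $i\leq j$ with the subalgebra generated by $\zeta^{2^{j+1}}$. So change of rings gives $H^{B'}(K)=H^B(K'\otimes V)$, where $V$ surjects onto $k$ with kernel in degrees $\geq6$.

Suppose that $H^B_{n,d}(K')\neq0$ in a bidegree of weight less than $\nu$, with $n$ minimal. Since $H^B_{n,d}(K'\otimes V)=0$, we get $H^B_{n-i,d+1-i}(K')\neq0$ for some $i\geq6$. This bidegree has smaller rank and no larger weight, a contradiction.
\end{proof}

\begin{proposition}\label{prop:line}
$H^D(C)$ lies in weights $\geq-45$.
\end{proposition}

\begin{proof}
Let $B_2=(\Delta/(e,\delta))^\vee$ and $B_3=(\Delta/(e,\delta,\rho))^\vee$. By Theorem~\ref{thm:C}, $B_2$ vanishes in degrees $1,2,3$, and in degrees $4$ and $5$ it consists of the primitives of $D$. We work up the chain $B_3\subset B_2\subset B_1\subset D$, using Lemma~\ref{lem:steps} at each step.

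\smallskip\noindent\textbf{Step 1.} If $B_3$ vanishes in degree $5$, the cobar complex shows that $H^{B_3}(k)$ lies in weights $\geq0$. Otherwise, let $\omega$ span $B_3^\vee$ in degree $5$. The dual primitive has non-zero square, so some element of degree $10$ has reduced coproduct $\omega\otimes\omega$. Hence $[\omega]^2=0$. The augmentation ideal of $B_3^\vee/(\omega)$ begins in degree at least $6$. So in either case $H^{B_3}(k)$ lies in weights $\geq-1$.

\smallskip\noindent\textbf{Step 2.} In the same way, $\tau^2\neq0$ gives $[\rho]^2=0$ in $H^{B_2}(k)$. The class $[\rho]$ has weight $-2$, so $H^{B_2}(k)$ lies in weights $\geq-3$.

\smallskip\noindent\textbf{Step 3.} It follows that $H^{B_1}(k/[\delta])$ lies in weights $\geq-3$. The class $[\delta]$ has weight $-3$, so $H^{B_1}(k/[\delta]^4)$ lies in weights $\geq-12$. By Lemma~\ref{lem:matrix}, so does $H^{B_1}(C)$.

\smallskip\noindent\textbf{Step 4.} Therefore $H^D(C/(h_0,h_1,h_2))$ lies in weights $\geq-12$. The coproduct of $\delta$ gives $h_0h_1=0$. Applying the algebraic Steenrod operation $\mathrm{Sq}^1$ gives $h_1^3=h_0^2h_2$, so $h_1^4=0$. Applying $\mathrm{Sq}^0$ then gives $h_2^4=0$. Since $M=k/h_0$, the long exact sequences show that $h_0^2$ annihilates $H^D(M)$ and that $h_0^4$ annihilates $H^D(C)$. The classes $h_2,h_1,h_0$ have weights $-2,-4,-5$. Removing them in this order gives the bound $-12-3(2+4+5)=-45$.
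\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition~\ref{prop:line} and Lemma~\ref{lem:descent}, $H_{n,d}(\gR/(\sigma,v))=0$ for $6d<5n-45$. By \cite[Theorem A]{KMP}, the homology of $\tilde\gR/(\sigma,v)$ vanishes after inverting $2$ in the larger range $d<n-3$. These groups are finitely generated, so $H_{n,d}(\tilde\gR/(\sigma,v))=0$ for $6d<5n-45$. The long exact sequence for $v$ now gives the stated ranges.

By Lemma~\ref{lem:matrix}, the class $v^j(1)$ restricts to $[\delta]^{4j}$ on the bottom cell over $\Lambda(Q_1)$. So it is non-zero.
\end{proof}

\subsection{Optimality}\label{sec:optimal}
No other choice of secondary stabilisation map gives a shorter period or a larger slope. We prove this with coefficients in $k$, which implies the same with coefficients in $\Z$.

\begin{proposition}
Let $f\colon\Sigma^{a,b}\gR/\sigma\to\gR/\sigma$ be a map of $\gR$-modules with $a>0$. Suppose that the homology of its cofibre vanishes for $d<\lambda n-c$. Then $\lambda\leq5/6$. If $\lambda>2/3$, then $(a,b)$ is a multiple of $(12,8)$.
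\end{proposition}

\begin{proof}
We may assume that $\lambda\leq1$. By Lemma~\ref{lem:descent}(i), the cokernel of $f$ on $H^B(M)$ vanishes for $d<\lambda n-c$, for every sub-Hopf algebra $B\subseteq D$.

The ring $H^{\mathcal E}(k)$ is polynomial on classes of bidegrees $(3,2)$ and $(6,5)$, and $H^{\mathcal E}(M)$ is free of rank $2$ over it. The determinant of $f$ is not a unit, so the cokernel is infinite-dimensional. It lies in the region $6d\leq5n+1$, and hence $\lambda\leq5/6$.

Now let $\lambda>2/3$. Then the determinant of $f$ over $H^{\Lambda(Q_1)}(k)$ must be non-zero. This ring is polynomial on $[\delta]$, so $(a,b)=(3j,2j)$ and $f$ is triangular with non-zero diagonal. Thus $f(1)$ and $f^2(1)$ are non-zero in $H^{\cA(1)}(M)$. By (a), both $j$ and $2j$ are congruent to $0$ or $1$ modulo $4$. So $4$ divides $j$.
\end{proof}

The methods of this paper are $2$-primary and stop at slope $1$. They do not decide whether the slope $1$ of \cite{KMP} can be improved at primes $p\geq5$, and they do not determine $\Delta$ in all degrees.

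\end{document}
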